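\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\cube}{\{-1,1\}^N}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}

\title{A Proof of the Polynomial Compatibility Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Polynomial Compatibility Conjecture of Austrin, Chung, Chung, Fu, Lin, and Mahmoody (CRYPTO 2022). If two distributions on unit-norm polynomials of degree $d$ have all average influences below $1/(8d^5)$, then they contain polynomials that are nonzero at a common point. This holds over every finite product space. It was previously known for influences exponentially small in $d$. As a consequence, the quantum black-box separations of non-interactive commitments and of injective one-way functions from one-way functions, due to Chung, Lin, and Mahmoody, become unconditional.

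On the Boolean cube we prove a stronger, robust statement. Influences below $c/(d^4\log^2 d)$ force the mean square of the product to be at least $d^{-O(d)}$, whatever the number of variables. This bound is optimal up to the logarithmic factor in its exponent. It yields a classical polynomial-query attack on every $d$-query key agreement protocol with classical messages in the quantum random oracle model whose error is at most $d^{-Cd}$, with no restriction on rounds or quantum memory.

Finally, we show that the influence threshold cannot be raised to $d^{-2+\eta}$ for any $\eta>0$.
\end{abstract}

\tableofcontents

\section{Introduction}

We study when two low-degree polynomials must be nonzero at a common point. The question comes from quantum cryptography, where it replaces a basic step in classical random oracle arguments.

\paragraph{Compatibility and Black-Box Separations.}
A classical party knows a short list of values of a random oracle. If two distributions on such lists put little weight on each address, then independent samples are likely to be disjoint, and a single oracle is consistent with both. Arguments of this kind separate key agreement \cite{IR89,BM09} and non-interactive commitments \cite{MP12} from one-way functions.

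A party making $d$ quantum queries has no such list. Its amplitudes are polynomials of degree at most $d$ in the oracle, and an oracle is consistent with an outcome when the corresponding amplitude is nonzero. Influences play the role of address weights. Austrin et al.\ conjectured that the classical principle survives in this form. (Degree and influence are defined in Section~\ref{sec:prelim}.)

\begin{conjecture}[Polynomial Compatibility \cite{ACC22}]\label{conj:pcc}
There are a finite abelian group $\mathcal Y$ and a function $\delta(d)=1/\mathrm{poly}(d)$ such that the following holds for all $d$ and $N$. Let $\mathbf F,\mathbf G$ be distributions on functions $\mathcal Y^N\to\mathbb C$ of degree at most $d$ and $L^2$ norm $1$. Suppose that
\[
\E_{f\sim\mathbf F}\Inf_i(f)\le\delta(d)
\quad\text{and}\quad
\E_{g\sim\mathbf G}\Inf_i(g)\le\delta(d)
\qquad\text{for all } i\in[N].
\]
Then $f(x)g(x)\ne0$ for some $f\in\mathrm{supp}(\mathbf F)$, $g\in\mathrm{supp}(\mathbf G)$, and $x\in\mathcal Y^N$.
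\end{conjecture}

They proved the statement for a threshold exponentially small in $d$, and showed that it fails at a threshold of order $1/d$. The conjecture has since served as the hypothesis of impossibility results for key agreement \cite{ACC22}, public-key encryption \cite{BGVV23}, and commitments and injective one-way functions \cite{CLM23}. Li, Li, Li, and Liu \cite{LLLL26} recently obtained the application to perfectly complete key agreement unconditionally. To our knowledge, the conjecture itself has remained open.

\paragraph{Robustness.}
The conclusion of Conjecture~\ref{conj:pcc} is only that a product is nonzero. This says nothing about a protocol that errs with any positive probability, so we also ask:
\begin{quote}
\emph{Do small influences force the product to be large, by an amount that does not depend on the number of variables?}
\end{quote}
We prove the conjecture and answer this question affirmatively on the Boolean cube. Section~\ref{sec:results} states the results, Section~\ref{sec:tech} outlines the proofs, and Section~\ref{sec:related} compares them with earlier work.

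\subsection{Results}\label{sec:results}

We work with polynomials taking values in a Euclidean space. A distribution giving probability $p_j$ to $f_j$ corresponds to $\Phi=(\sqrt{p_j}f_j)_j$, whose influences are the average influences of the distribution. We write $|\cdot|$ for the Euclidean norm and $\|\Phi\|^2=\E_x|\Phi(x)|^2$.

\paragraph{Compatibility.} Our first theorem has no dependence on the alphabet.

\begin{theorem}[Polynomial Compatibility]\label{thm:pcc}
Let $\Phi,\Psi$ be vector-valued functions of degree at most $d\ge1$ on a finite product probability space, with $\|\Phi\|=\|\Psi\|=1$. If all their influences are less than $1/(8d^5)$, then there is a point at which both are nonzero. In particular, Conjecture~\ref{conj:pcc} holds for every finite abelian group.
\end{theorem}

Our main technical result improves the threshold on the cube and bounds the size of the product.

\begin{theorem}[Robust Compatibility]\label{thm:robust}
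There are universal constants $c,C>0$ such that the following holds for all $d\ge2$ and all $N$. Let $\Phi,\Psi$ be vector-valued functions of degree at most $d$ on $\cube$, with $\|\Phi\|=\|\Psi\|=1$. If all their influences are at most $c/(d^4\log^2d)$, then
\[
\E_x\bigl[\,|\Phi(x)|^2\,|\Psi(x)|^2\,\bigr]\ \ge\ d^{-Cd}.
\]
\end{theorem}

\paragraph{Limitations.} The next theorem places the optimal exponent of the threshold on the cube between $2$ and $4$. It also shows that the lower bound on the product must be exponentially small.

\begin{theorem}[Limits of Compatibility]\label{thm:limits}
The following hold for real polynomials on the Boolean cube.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every $\eta\in(0,1)$ and infinitely many $d$, there are unit-norm $f,g$ of degree at most $d$, with all influences at most $d^{-2+\eta}$, such that $fg\equiv0$.
\item For every $d\ge1$ and $\delta>0$, there are unit-norm $f,g$ of degree $d$, with all influences at most $\delta$, such that $\E[f^2g^2]\le2^{-d}$.
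\end{enumerate}
\end{theorem}

\paragraph{Cryptographic Consequences.}
Chung, Lin, and Mahmoody \cite{CLM23} proved the following statements assuming Conjecture~\ref{conj:pcc}. We use their definitions, in which both the construction and the security reduction may be quantum. Theorem~\ref{thm:pcc} removes the assumption.

\begin{corollary}[Theorem~\ref{thm:pcc} with \cite{CLM23}]
There is no quantum fully black-box construction from one-way functions of perfectly complete non-interactive commitments with a classical commitment message, even if the opening is quantum. The same holds for injective one-way functions.
\end{corollary}

Theorem~\ref{thm:robust} gives an attack on protocols that can fail. Consider two quantum parties who start in a product state, query a uniformly random $x\in\cube$ in superposition, exchange public classical messages, and each output one bit.

\begin{theorem}[Key Agreement with Small Error]\label{thm:ka}
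Suppose that each party makes at most $q\ge1$ queries, and let $d=2q$. Suppose that the two outputs differ with probability $\gamma$. For every $\eta\in(0,1)$, an eavesdropper who sees the transcript and makes $O(d^5\log^2d/\eta)$ classical queries in expectation outputs a bit equal to both outputs with probability at least
\[
1-\eta-d^{O(d)}\gamma .
\]
The bounds do not depend on $N$, the number of rounds, the message lengths, or the parties' quantum memory.
\end{theorem}

\begin{remark}[What Remains Open]
Theorem~\ref{thm:ka} needs $\gamma\le d^{-C'd}$ for a large constant $C'$. It does not settle many-round key agreement with arbitrary negligible error. By Theorem~\ref{thm:limits}(ii), no improvement of Theorem~\ref{thm:robust} that uses only degree and influences can give an inverse-polynomial bound.
\end{remark}

\subsection{Techniques}\label{sec:tech}

\paragraph{Exact Zeros.}
Theorem~\ref{thm:pcc} follows by combining two known arguments. The first is the decision tree construction of Kothari, Kovacs-Deak, Wang, and Yang for rational degree \cite{KKWY26}. Suppose that $\Phi$ and $\Psi$ have disjoint supports, and let $y$ maximize $|\Phi|$. Each top-degree monomial of $\Psi$ contains a block of coordinates on which changing $y$ makes $\Phi$ vanish. A bounded low-degree polynomial has few disjoint blocks of this kind, so few queries reduce the degree of $\Psi$. After $d$ rounds, one of the two polynomials vanishes identically.

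The second is the hybrid argument of O'Donnell, Saks, Schramm, and Servedio \cite{OSSS05}, which we apply in $L^2$, one round at a time. It shows that a polynomial with small influences keeps most of its norm at most leaves of a shallow tree. Only the influences of the original polynomial enter. This matters because influences can become large after a restriction.

\paragraph{Why Approximate Zeros Are Harder.}
The first argument breaks when the product is merely small in $L^2$. A top coefficient of $\Psi$ can be arbitrarily small. Moreover, the maximum of a unit-norm polynomial can grow like $N^{d/2}$, so $L^2$ information is of little use at a maximizer. We replace each ingredient.

In place of the degree we use the potential $Z_\lambda(\Psi)=\sum_S\lambda^{|S|}|\widehat\Psi(S)|^2$, with $\lambda=d^{O(1)}$. It starts at most $\lambda^d$ and never falls below the squared norm. We show that $O(d^2)$ queries halve it in expectation.

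\paragraph{A Typical Local Maximum.}
In place of the maximizer we use a random point. We sample $x$ with probability proportional to
\[
M(x)=\max_y\ |\Phi(y)|^2e^{-\eps\,\mathrm{dist}(x,y)}
\]
and move to the maximizing $y$. The penalty makes $y$ an approximate local maximum. Sampling according to $M$ makes the derivatives of $\Phi$ near $y$ small relative to $|\Phi(y)|$. The law of $y$ is also close enough to uniform that every polynomial of degree $j$ is typically at most $d^{O(j)}$ times its $L^2$ norm there.

\paragraph{Division.}
At this point we can divide the small product by $\Phi$, using the discrete Leibniz rule, along any set of coordinates that contains no sensitive block. Such sets therefore carry little of the potential. The remaining sets contain sensitive blocks, and $O(d^2)$ coordinates meet most of them.

\subsection{Related Work}\label{sec:related}

The closest cryptographic result is the polynomial-query attack of \cite{LLLL26} on perfectly complete key agreement with any number of rounds. For imperfect completeness, Kitagawa, Nishimaki, Villanyi, and Yamakawa \cite{KNVY26} treat protocols in which some of the honest queries are classical. Cakan, Khurana, and Tomer \cite{CKT26} rule out public-key encryption with classical keys, and \cite{CE26} studies two-message protocols. These results tolerate much larger errors than Theorem~\ref{thm:ka}, but they restrict the protocol.

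Conjecture~\ref{conj:pcc} resembles the Aaronson--Ambainis conjecture \cite{AA14}, recently proved by Turturean \cite{Tur26}. That theorem concerns polynomials bounded at every point. The polynomials here arise by conditioning on a transcript and are bounded only in $L^2$. We do not use Turturean's theorem.

Besides \cite{KKWY26,OSSS05}, our proofs use degree reduction through top monomials \cite{Mid04}, the block sensitivity bound of Nisan and Szegedy \cite{NS94}, and its fractional version due to Anshu, Ben-David, and Kundu \cite{ABK21}. We prove the forms that we need. Theorem~\ref{thm:limits}(ii) uses the density $(1+Z)^2/2$ for a normalized sum of signs $Z$, which is also the density in Oliveira's correlation-biased sampler \cite{Oli26}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Product Spaces}

Let $(\Omega,\mu)$ be a product of $N$ finite probability spaces, each with full support. Functions take values in finite-dimensional real Euclidean spaces, and we identify $\mathbb C$ with $\mathbb R^2$. We write $\|P\|_p=(\E|P|^p)^{1/p}$ and $\|P\|=\|P\|_2$.

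Let $P=\sum_SP^{=S}$ be the orthogonal Efron--Stein decomposition \cite{OD14}. Thus $P^{=S}$ depends only on the coordinates in $S$ and has mean zero in each of them. The \emph{degree} of $P$ is the largest $|S|$ with $P^{=S}\neq0$, and
\[
\Inf_i(P)=\sum_{S\ni i}\|P^{=S}\|^2 .
\]
On $\mathcal Y^N$ these are the usual Fourier degree and influence. A \emph{restriction} $\rho$ fixes some coordinates, and $P_\rho$ is the resulting function of the others.

\subsection{The Boolean Cube}

On $\cube$ we use the uniform measure. We identify $P$ with its multilinear expansion $\sum_S\widehat P(S)\chi_S$, where $\chi_S(x)=\prod_{i\in S}x_i$. Let $\partial_S$ be the mixed partial derivative in the variables of $S$, and let $x^B$ be $x$ with the coordinates in $B$ flipped. For $\lambda>0$, define
\[
J_\lambda P(x)=\bigl(\lambda^{|S|/2}\partial_SP(x)\bigr)_{S\subseteq[N]},
\qquad
Z_\lambda(P)=\sum_S\lambda^{|S|}|\widehat P(S)|^2 .
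\]
If $\deg P\le j$, then $J_\lambda P$ is a vector-valued polynomial of degree at most $j$, and
\begin{equation}\label{eq:jet}
\|J_\lambda P\|^2=\sum_S(1+\lambda)^{|S|}|\widehat P(S)|^2\le(1+\lambda)^j\|P\|^2 .
\end{equation}
Taylor's formula gives $P(x^B)=\sum_{V\subseteq B}(-2)^{|V|}\chi_V(x)\partial_VP(x)$. By Cauchy--Schwarz, for every $a>0$,
\begin{equation}\label{eq:taylor}
|P(x^B)|^2\le(1+a)^{|B|}\,|J_{4/a}P(x)|^2\le e^{a|B|}\,|J_{4/a}P(x)|^2 .
\end{equation}
We also use hypercontractivity: if $\deg P\le j$ and $p\ge2$, then
\begin{equation}\label{eq:hyper}
\|P\|_p^2\le(p-1)^j\|P\|^2 .
\end{equation}
The scalar case is in \cite{OD14}. The vector case follows by applying the triangle inequality in $L^{p/2}$ to the squared coordinates of $P$.

\subsection{Univariate Polynomials}

Let $T_d$ be the Chebyshev polynomial. We use three classical facts about a real polynomial $p$ of degree at most $d$, where $0<a<1$:
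\begin{itemize}
\item $\max_{[0,1]}|p'|\le2d^2\max_{[0,1]}|p|$ (Markov);
\item $|p(1)|\le T_d(1/a)\max_{[-a,a]}|p|$ (Chebyshev);
\item $\max_{[-a,a]}p^2\le(d+1)^2\,\E_{t\in[-a,a]}\,p(t)^2$, with $t$ uniform (expand in Legendre polynomials).
\end{itemize}

\begin{lemma}[Sensitivity Bound]\label{lem:ns}
Let $F\colon\{0,1\}^m\to[-A,A]$ have degree at most $D$. If $F(e_j)\le F(0)-\beta$ for every unit vector $e_j$, where $\beta>0$, then $m\le2AD^2/\beta$.
\end{lemma}

\begin{proof}
Let $p(t)$ be the mean of $F$ on independent bits of mean $t$. Then $\deg p\le D$, $|p|\le A$ on $[0,1]$, and $p'(0)=\sum_j(F(e_j)-F(0))\le-m\beta$. Apply the first fact.
\end{proof}

For $d\ge2$, put $a=1-d^{-2}$. Choose $t$ uniformly in $[-a,a]$, and then choose $\xi\in\cube$ with independent coordinates of mean $t$. Define $\cN G(z)=\E\,G(z\xi)$, where the product is coordinatewise. This operator preserves the mean of $G$.

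\begin{lemma}[Derivatives from Noise]\label{lem:noise}
If $F\colon\cube\to\mathbb R$ has degree at most $d$, then for all $z\in\cube$ and $j\ge0$,
\[
\sum_{|V|=j}\partial_VF(z)^2\le36(d+1)^2d^{2j}\,\cN(F^2)(z).
\]
\end{lemma}

\begin{proof}
Expanding $F(z\xi)$ around $tz$ and using independence gives
\[
\E[F(z\xi)^2\mid t]=\sum_V(1-t^2)^{|V|}\partial_VF(tz)^2\ \ge\ d^{-2j}\sum_{|V|=j}\partial_VF(tz)^2 .
\]
We have $T_d(1/a)\le\exp\bigl(d\sqrt{2(1/a-1)}\bigr)\le e^{\sqrt{8/3}}<6$. The second and third facts, applied to $t\mapsto\partial_VF(tz)$, therefore give $\partial_VF(z)^2\le36(d+1)^2\,\E_t\,\partial_VF(tz)^2$. Sum over $V$.
\end{proof}

\subsection{Decision Trees}

A decision tree has \emph{$R$ rounds and width $w$} if in each of $R$ rounds it reads at most $w$ new coordinates, chosen from the earlier answers. It may stop early. We identify its leaf with the restriction formed by the answers.

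\begin{lemma}[Norms at the Leaves; cf.\ \cite{OSSS05}]\label{lem:tree}
Let $\|P\|=1$ and $\Inf_i(P)\le\delta$ for all $i$. Let $\rho$ be the leaf reached on $x\sim\mu$ by a tree with $R$ rounds and width $w$. Then
\[
\E_\rho\bigl(\|P_\rho\|-1\bigr)^2\le2R^2w\delta .
\]
\end{lemma}

\begin{proof}
Let $x'\sim\mu$ be independent of $x$. Run the tree on $x$, and let $H_t$ be the set read in round $t$. Obtain $z_t$ from $x$ by replacing the coordinates in $H_1\cup\dots\cup H_t$ with those of $x'$. In particular, $z_0=x$.

Condition on the answers in the first $t-1$ rounds. Then $H_t$ is fixed, $z_{t-1}$ has law $\mu$, and $z_t$ is obtained from $z_{t-1}$ by independently resampling $H_t$. The conditional mean of $|P(z_t)-P(z_{t-1})|^2$ is therefore
\[
2\sum_{S\cap H_t\ne\emptyset}\|P^{=S}\|^2\le2w\delta .
\]
The triangle inequality in $L^2$ gives $\E|P(x)-P(z_R)|^2\le2R^2w\delta$.

Now condition on $\rho$. The conditional $L^2$ norm of $P(x)$ is $\|P_\rho\|$. That of $P(z_R)$ is $1$, because $z_R$ has conditional law $\mu$. Hence $(\|P_\rho\|-1)^2\le\E[\,|P(x)-P(z_R)|^2\mid\rho\,]$. Average over $\rho$.
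\end{proof}

\section{Compatibility over Product Spaces: Proof of Theorem~\ref{thm:pcc}}

We begin with one round of degree reduction, adapting \cite{KKWY26} to vector values and arbitrary alphabets.

\begin{lemma}[Degree Reduction]\label{lem:reduce}
Let $\Phi,\Psi$ have degree at most $d$ and disjoint supports, and suppose that neither is identically zero. Then $\deg\Psi\ge1$, and there is a set $H$ of at most $2d^3$ coordinates such that every assignment to $H$ lowers the degree of $\Psi$.
\end{lemma}

\begin{proof}
Let $y$ maximize $|\Phi|$, and put $\phi(z)=\langle\Phi(y),\Phi(z)\rangle/|\Phi(y)|^2$. Then $\phi(y)=1$ and $|\phi|\le1$. Since $\Psi(y)=0$ and $\Psi\not\equiv0$, its degree $k$ is positive.

Choose a maximal family $S_1,\dots,S_m$ of disjoint sets of size $k$ with $\Psi^{=S_j}\ne0$. Fix the coordinates outside $S_j$ according to $y$. Every component other than $\Psi^{=S_j}$ then becomes a function of a proper subset of $S_j$, so it is orthogonal to $\Psi^{=S_j}$. The restricted function is thus nonzero. Hence some $z^{(j)}$ agrees with $y$ outside $S_j$ and satisfies $\Psi(z^{(j)})\ne0$. It follows that $\phi(z^{(j)})=0$.

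For $u\in\{0,1\}^m$, modify $y$ by copying $z^{(j)}$ on $S_j$ whenever $u_j=1$, and let $F(u)$ be the value of $\phi$ at the resulting point. Each component of $\phi$ depends on at most $d$ of the bits $u_j$, so $\deg F\le d$. Also $F(0)=1$, $F(e_j)=0$, and $|F|\le1$. Lemma~\ref{lem:ns} gives $m\le2d^2$.

Take $H=\bigcup_jS_j$. By maximality, $H$ meets every $S$ of size $k$ with $\Psi^{=S}\ne0$. After $H$ is fixed, every component depends on at most $k-1$ coordinates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pcc}]
Suppose that the supports are disjoint, and let $\delta$ be the largest influence of either function. Build a tree that reads the set given by Lemma~\ref{lem:reduce} as long as both restricted functions are nonzero. It has at most $d$ rounds and width $2d^3$. At every leaf, $\Phi_\rho\equiv0$ or $\Psi_\rho\equiv0$. By Lemma~\ref{lem:tree}, each of these events has probability at most $4d^5\delta$. Thus $8d^5\delta\ge1$, which proves the first assertion.

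Now let $\mathbf F,\mathbf G$ be as in Conjecture~\ref{conj:pcc}, with $\delta(d)=1/(9d^5)$. By Carath\'eodory's theorem, we may replace each by a distribution on a finite subset of its support with the same $N$ average influences. Apply the first assertion to $\Phi=(\sqrt{p_j}f_j)_j$ and $\Psi=(\sqrt{q_j}g_j)_j$, where $p_j,q_j$ are the probabilities. At a point where both vectors are nonzero, some $f_j$ and some $g_{j'}$ are nonzero.
\end{proof}

\section{Robust Compatibility: Proof of Theorem~\ref{thm:robust}}

Throughout this section, $d\ge2$ and $\eps=1/(300d^5)$. For nonzero $\Phi,\Psi$ on the cube, define their \emph{overlap} by
\[
\omega(\Phi,\Psi)=\frac{\|\Phi\otimes\Psi\|^2}{\|\Phi\|^2\|\Psi\|^2},
\qquad\text{where}\qquad
\|\Phi\otimes\Psi\|^2=\E_x\,|\Phi(x)|^2|\Psi(x)|^2 .
\]

\subsection{A Typical Local Maximum}

\begin{lemma}[Choice of the Point]\label{lem:point}
There are numbers $K,\lambda\in[10,d^{O(1)}]$, depending only on $d$, with the following property. Let $\Phi,\Psi$ have norm $1$, degree at most $d$, and overlap $\omega$. Then there are $y\in\cube$ and a real polynomial $\phi$ of degree at most $d$, with $\phi(y)=1$, such that:
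\begin{enumerate}[label=\textup{(\alph*)}]
\item $|\phi(y^U)|\le e^{\eps|U|/2}$ for every $U\subseteq[N]$;
\item $\sum_{|V|=j}\partial_V\phi(y^U)^2\le K^j$ whenever $|U|\le d$ and $j\ge1$;
\item $\sum_S|\partial_S(\phi\Psi)(y)|^2\le100(2K)^{2d}\omega$;
\item $\sum_S\lambda^{|S|}|\partial_S\Psi(y)-\widehat\Psi(S)|^2\le Z_\lambda(\Psi)/16$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $L=d\ln(3(1+8/\eps))$ and $r=4L/\eps$, and let
\[
K=\max\bigl\{720(d+1)^2d^2,\ 4e^2L(1+4r)\bigr\},\qquad\lambda=196Kd .
\]
Define
\[
M(x)=\max_{B\subseteq[N]}|\Phi(x^B)|^2e^{-\eps|B|}.
\]
Then $M>0$ and $\E M\ge\|\Phi\|^2=1$. Let $\sigma$ be the distribution with density $h=M/\E M$. Draw $x\sim\sigma$, let $B=B(x)$ attain the maximum, and put
\[
y=x^B,\qquad\phi(z)=\frac{\langle\Phi(y),\Phi(z)\rangle}{|\Phi(y)|^2}.
\]

\paragraph{Polynomials at the Random Point.}
Applying \eqref{eq:taylor} with $a=\eps/2$ gives
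\begin{equation}\label{eq:envelope}
M(x)\,e^{\eps|B|/2}\le|J_{8/\eps}\Phi(x)|^2 .
\end{equation}
By \eqref{eq:jet}, $\E_\sigma e^{\eps|B|/2}\le e^L$. The event $G=\{|B|\le r\}$ therefore fails with probability at most $e^{-L}\le1/10$.

By \eqref{eq:envelope}, \eqref{eq:hyper}, and \eqref{eq:jet}, we also have $\|h\|_2\le\|J_{8/\eps}\Phi\|_4^2\le e^L$. Let $p=2L\ge2$, and let $p'$ be the conjugate exponent. Interpolating with $\|h\|_1=1$ gives $\|h\|_{p'}\le\|h\|_2^{2/p}\le e$.

Let $P$ be any fixed vector-valued polynomial of degree at most $j$, where $j\ge1$. Use \eqref{eq:taylor} with $a=1/r$, then H\"older's inequality, and then \eqref{eq:hyper} and \eqref{eq:jet}:
\begin{equation}\label{eq:typical}
\E_\sigma\bigl[\mathbf 1_G|P(y)|^2\bigr]
\le e\,\E\bigl[h\,|J_{4r}P|^2\bigr]
\le e^2\|J_{4r}P\|_{2p}^2
\le e^2\bigl(4L(1+4r)\bigr)^j\|P\|^2
\le K^j\|P\|^2 .
\end{equation}

\paragraph{Items (a) and (b).}
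For all $U$ and $\xi$, the point $y^U\xi$ differs from $x\xi$ in at most $|B|+|U|$ coordinates. Since $|\Phi(y)|^2=M(x)e^{\eps|B|}$,
\[
\phi(y^U\xi)^2\le\frac{|\Phi(y^U\xi)|^2}{|\Phi(y)|^2}\le e^{\eps|U|}\,\frac{M(x\xi)}{M(x)} .
\]
Taking $\xi=(1,\dots,1)$ proves (a).

Next, $\E_\sigma[\cN M(x)/M(x)]=\E[\cN M]/\E M=1$. Except with probability $1/10$, we therefore have $\cN M(x)\le10M(x)$. In that case $\cN(\phi^2)(y^U)\le10e^{\eps d}\le20$ for all $|U|\le d$ simultaneously. Lemma~\ref{lem:noise} bounds the sum in (b) by $720(d+1)^2d^{2j}\le K^j$.

\paragraph{Item (c).}
We have $\sigma(M<1/10)\le1/10$. Outside this event, $|\Phi(y)|^2\ge M(x)\ge1/10$. The function $\phi\Psi$ is the image of $\Phi\otimes\Psi$ under a linear map of norm $1/|\Phi(y)|$. Hence the sum in (c) is at most $10\,|J_1(\Phi\otimes\Psi)(y)|^2$.

Since $\deg(\Phi\otimes\Psi)\le2d$, equations \eqref{eq:typical} and \eqref{eq:jet} give
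\[
\E_\sigma\bigl[\mathbf 1_G|J_1(\Phi\otimes\Psi)(y)|^2\bigr]\le(2K)^{2d}\omega .
\]
The random variable exceeds ten times this bound with probability at most $1/10$.

\paragraph{Item (d).}
Let $P_j$ be the homogeneous part of degree $j$ of $J_\lambda\Psi$. Then $P_0=(\lambda^{|S|/2}\widehat\Psi(S))_S$, so the sum in (d) equals $|\sum_{j\ge1}P_j(y)|^2$. Moreover,
\[
\|P_j\|^2=\sum_S\binom{|S|}{j}\lambda^{|S|-j}|\widehat\Psi(S)|^2\le(d/\lambda)^jZ_\lambda(\Psi).
\]
By \eqref{eq:typical} and the triangle inequality in $L^2(\sigma)$,
\[
\E_\sigma\Bigl[\mathbf 1_G\Bigl|\sum_{j\ge1}P_j(y)\Bigr|^2\Bigr]
\le\Bigl(\sum_{j\ge1}14^{-j}\Bigr)^2Z_\lambda(\Psi)=\frac{Z_\lambda(\Psi)}{169}.
\]
So the probability that $G$ holds and (d) fails is at most $16/169<1/10$.

We have excluded five events, each of probability at most $1/10$. Any $x$ outside them gives the required $y$ and $\phi$.
\end{proof}

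\subsection{Sensitive Blocks}

Fix $y$ and $\phi$ from Lemma~\ref{lem:point}. Call $B\subseteq[N]$ \emph{sensitive} if $|B|\le d$ and $\phi(y^B)<1/2$. The next lemma is a local form of the bound in \cite{ABK21}.

\begin{lemma}[A Popular Coordinate]\label{lem:popular}
Under every probability distribution on sensitive sets, some coordinate belongs to the random set with probability at least $\theta=1/(200d^2)$.
\end{lemma}

\begin{proof}
Suppose that every coordinate $i$ has probability $p_i<\theta$. Note that $\sum_ip_i\le d$. Put $m=300d^4$ and $k=9d^2$, and draw $B_1,\dots,B_m$ independently. The probability that some coordinate lies in $k$ or more of them is at most
\[
\sum_i\binom mkp_i^k\le\frac d\theta\Bigl(\frac{em\theta}k\Bigr)^k\le200d^3\,2^{-9d^2}<1 .
\]
Fix sets for which this does not happen.

Let $\ell=6d$ and
\[
g(s)=\tfrac12\Bigl(1-T_\ell\bigl(1-s(1-\cos(\pi/\ell))\bigr)\Bigr).
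\]
Then $g(0)=0$ and $g(1)=1$. Also $0\le g\le1$ on $[0,k]$, because $k(1-\cos(\pi/\ell))\le\pi^2/8<2$. For $u\in\{0,1\}^m$, define
\[
F(u)=\phi(v(u)),\qquad v_i(u)=y_i\Bigl(1-2g\Bigl(\sum_{j:\,i\in B_j}u_j\Bigr)\Bigr).
\]
By multilinearity, $F(u)$ is an average of values $\phi(y^U)$ with $U\subseteq\bigcup_jB_j$. This union has size at most $md=1/\eps$, so Lemma~\ref{lem:point}(a) gives $|F|\le2$. Moreover, $\deg F\le6d^2$, $F(0)=1$, and $F(e_j)=\phi(y^{B_j})<1/2$. Lemma~\ref{lem:ns} now gives $m\le288d^4$, a contradiction.
\end{proof}

Let $\cD$ be the family of sets of size at most $d$ that contain no sensitive set. It is closed under taking subsets.

\begin{lemma}[Division]\label{lem:division}
In the setting of Lemma~\ref{lem:point},
\[
\sum_{S\in\cD}\lambda^{|S|}|\partial_S\Psi(y)|^2\le1600\,(100dK^3\lambda)^d\,\omega .
\]
\end{lemma}

\begin{proof}
Write $D_iP(z)=(P(z^{\{i\}})-P(z))/2$ and $D_S=\prod_{i\in S}D_i$. Then $|D_SP(z)|=|\partial_SP(z)|$ on the cube. Iterating the identity
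$D_i(\phi\Psi)(z)=\phi(z^{\{i\}})D_i\Psi(z)+D_i\phi(z)\Psi(z)$ gives
\[
D_S(\phi\Psi)(y)=\sum_{U\subseteq S}(D_{S\setminus U}\phi)(y^U)\,D_U\Psi(y).
\]
Put $\kappa=(25dK)^{-1/2}$. For $S\in\cD$ and $j\ge1$, define
\[
a_S=\kappa^{|S|}|\partial_S\Psi(y)|,\qquad
b_S=|\partial_S(\phi\Psi)(y)|,\qquad
c^{(j)}_S=\kappa^j\sum_{\substack{U\subseteq S\\|S\setminus U|=j}}a_U\,|\partial_{S\setminus U}\phi(y^U)| .
\]
In the Leibniz formula, the term $U=S$ has coefficient $\phi(y^S)\ge1/2$. Isolating it and multiplying by $\kappa^{|S|}\le1$ gives
\begin{equation}\label{eq:isolate}
\tfrac12a_S\le b_S+\sum_{j\ge1}c_S^{(j)} .
\end{equation}
Regard $a$, $b$, and $c^{(j)}$ as Euclidean vectors indexed by $\cD$. The sum defining $c_S^{(j)}$ has at most $d^j$ terms. By Cauchy--Schwarz and Lemma~\ref{lem:point}(b),
\[
|c^{(j)}|^2\le(\kappa^2d)^j\sum_{U\in\cD}a_U^2\sum_{|V|=j}\partial_V\phi(y^U)^2\le25^{-j}|a|^2 .
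\]
Hence \eqref{eq:isolate} yields $|a|/2\le|b|+|a|/4$, so $|a|\le4|b|$. The sum in the statement is at most $(\lambda/\kappa^2)^d|a|^2\le16(25dK\lambda)^d|b|^2$. Finish with Lemma~\ref{lem:point}(c).
\end{proof}

\subsection{Halving the Potential}

Define $\omega_0=\bigl(25600\,(100dK^3\lambda)^d\bigr)^{-1}=d^{-O(d)}$.

\begin{lemma}[One Round]\label{lem:halve}
Let $\Phi,\Psi$ be nonzero, of degree at most $d$, and with $\omega(\Phi,\Psi)\le\omega_0$. Then there is a set $H$ of at most $400d^2$ coordinates such that a uniform assignment $\rho$ to $H$ satisfies
\[
\E_\rho Z_\lambda(\Psi_\rho)\le Z_\lambda(\Psi)/2 .
\]
\end{lemma}

\begin{proof}
By scaling, assume that both norms are $1$. Write $Z=Z_\lambda(\Psi)\ge1$, and consider the distribution $\nu(S)=\lambda^{|S|}|\widehat\Psi(S)|^2/Z$. Lemma~\ref{lem:division} gives
\[
\sum_{S\in\cD}\lambda^{|S|}|\partial_S\Psi(y)|^2\le1/16\le Z/16 .
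\]
Together with Lemma~\ref{lem:point}(d) and the triangle inequality, this gives $\nu(\cD)\le(1/4+1/4)^2=1/4$.

Every $S\notin\cD$ in the support of $\nu$ contains a sensitive set; fix one for each $S$. Build $H$ greedily. At each step, condition $\nu$ on the sets outside $\cD$ that $H$ does not yet meet, and stop if they have no mass. Otherwise, Lemma~\ref{lem:popular} provides a coordinate lying in at least a $\theta$ fraction of them, and we add it to $H$. After at most $2/\theta=400d^2$ steps,
\[
\nu(S\cap H=\emptyset)\le1/4+e^{-2}<0.4 .
\]
By orthogonality of the characters on $H$,
\[
\E_\rho Z_\lambda(\Psi_\rho)=\sum_S\lambda^{|S\setminus H|}|\widehat\Psi(S)|^2\le(0.4+1/\lambda)Z\le Z/2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:robust}]
Let $R=\lceil d\log_2\lambda\rceil+4=O(d\log d)$ and $w=400d^2$. Choose $c$ so that the hypothesis bounds all influences by $\delta=1/(64R^2w)$. Call a restriction $\rho$ \emph{active} if
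\[
\|\Phi_\rho\|\ge\tfrac12,\qquad\|\Psi_\rho\|\ge\tfrac12,\qquad\|\Phi_\rho\otimes\Psi_\rho\|^2\le\omega_0/16 .
\]
An active restriction has $\omega(\Phi_\rho,\Psi_\rho)\le\omega_0$. Build a tree that reads the set from Lemma~\ref{lem:halve} at each active node. It stops at the first inactive node, or after $R$ rounds. Let $\rho$ be its leaf on a uniform input.

Initially $Z_\lambda(\Psi)\le\lambda^d$. Applying Lemma~\ref{lem:halve} in each round gives
\[
\E\bigl[Z_\lambda(\Psi_\rho)\,\mathbf 1_{\rho\text{ active}}\bigr]\le2^{-R}\lambda^d\le1/16 .
\]
An active leaf has $Z_\lambda(\Psi_\rho)\ge\|\Psi_\rho\|^2\ge1/4$. So the leaf is active with probability at most $1/4$. By Lemma~\ref{lem:tree}, the probability that $\|\Phi_\rho\|<1/2$ or $\|\Psi_\rho\|<1/2$ is at most $16R^2w\delta=1/4$.

With probability at least $1/2$, the leaf therefore violates the third condition. Consequently,
\[
\|\Phi\otimes\Psi\|^2=\E_\rho\|\Phi_\rho\otimes\Psi_\rho\|^2\ge\omega_0/32\ge d^{-Cd}
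\]
for a universal constant $C$.
\end{proof}

\begin{remark}[Large Alphabets]
Unlike Theorem~\ref{thm:pcc}, the robust bound cannot be independent of the alphabet. Let $W$ count the zero coordinates of a point in $\mathcal Y^N$, where $|\mathcal Y|\ge N^2$. After normalization, the degree-one functions $W$ and $1-W$ have influences $O(1/N)$, while their overlap is $O(N/|\mathcal Y|)$.
\end{remark}

\section{Limits of Compatibility: Proof of Theorem~\ref{thm:limits}}

\subsection{The Influence Threshold: Proof of Item (i)}

We construct a Boolean function with very small influences whose certificates a quantum algorithm can find quickly. We use two published results. A read-once AND/OR/NOT formula with $n$ leaves can be evaluated with bounded error using $O(\sqrt n)$ quantum queries \cite{Rei11}. The output probabilities of a $q$-query algorithm are polynomials of degree at most $2q$ \cite{BBCMW01}.

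\paragraph{The Function.}
Fix a large integer $w$, and put $s=2^w$ and $m=ws$. Implicit constants below may depend on $w$. Consider the gate on $s$ disjoint groups of $w$ bits that outputs $0$ exactly when some group consists of ones.

The decreasing map $p\mapsto(1-p^w)^s$ has a fixed point $p\in(0,1/2)$. On independent inputs of mean $p$, the gate's output also has mean $p$, and a given input is pivotal with probability
\[
p^{w-1}(1-p^w)^{s-1}=\frac{p^w}{1-p^w}\le\frac2s=\frac{2w}{m}.
\]
Form a complete tree of these gates of depth $k$, with $n=m^k$ leaves. Compute each leaf from $r=\lceil3\log_2n\rceil$ fresh uniform bits, by testing whether they encode an integer below $\lfloor p2^r\rfloor$. Call the resulting function $F$.

The joint law of the leaves is within $n^{-2}$ in total variation of independent bits of mean $p$. Hence $|\E F-p|\le n^{-2}$, and each input bit is pivotal for $F$ with probability at most $(2w)^k/n+n^{-2}$.

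\paragraph{Finding a Certificate.}
A gate value $0$ is certified by $w$ children of value $1$. A value $1$ is certified by $s$ children of value $0$. Evaluate the root and select it. At each selected gate, evaluate its $m$ children and select a certificate of the above form for its claimed value. If there is none, abort. Finally, read the selected leaves classically. Output the claimed root value if they certify it, and abort otherwise.

The algorithm never outputs a wrong value. Repeating each evaluation $O(\log n)$ times makes the abort probability at most $1/n$. Claimed values alternate with depth, so at most $m^{\lceil j/2\rceil}$ nodes are selected at depth $j$. A leaf query costs at most $2r$ bit queries. The total number of queries is thus
\[
O\Bigl(r\log n\sum_{j=0}^km^{\lceil j/2\rceil}\sqrt{n/m^j}\Bigr)=O(\sqrt n\log^3n).
\]

\paragraph{The Polynomials.}
Let $P_b$ be the probability of output $b$. Both polynomials have degree at most some $d=\Theta(\sqrt n\log^3n)$. They satisfy $P_0P_1\equiv0$ and $|P_b-\mathbf 1_{F=b}|\le1/n$. In particular, $\|P_b\|=\Omega(1)$. Since $\sqrt{\Inf_i}$ is a seminorm bounded by the $L^2$ norm,
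\[
\Inf_i\bigl(P_b/\|P_b\|\bigr)=O\bigl((2w)^k/n\bigr)=O(n^{-1+\alpha}),\qquad\alpha=\frac{\log(2w)}{\log m}.
\]
Choose $w$ so that $2\alpha<\eta$. For all large $k$, these influences are at most $d^{-2+\eta}$. \qed

\subsection{The Size of the Overlap: Proof of Item (ii)}

Split $dn$ variables into $d$ blocks of size $n$. Let $X_j$ be the sum of block $j$ divided by $\sqrt n$, and set
\[
f=\prod_{j=1}^d\frac{1+X_j}{\sqrt2},\qquad g=\prod_{j=1}^d\frac{1-X_j}{\sqrt2}.
\]
Both have degree $d$ and norm $1$, and all their influences equal $1/(2n)$. Since $\E X_j^2=1$ and $\E X_j^4\le3$,
\[
\E[f^2g^2]=\prod_{j=1}^d\frac{\E(1-X_j^2)^2}{4}\le2^{-d}.
\]
Take $n\ge1/(2\delta)$. \qed

\section{Key Agreement with Small Error: Proof of Theorem~\ref{thm:ka}}

The eavesdropper learns influential coordinates, following \cite{ACC22}. We analyze it with Theorem~\ref{thm:robust}.

\begin{proof}
Fix a transcript $\tau$ and purify the local operations. A party's unnormalized final vector, for a given output, arises from at most $q$ oracle calls interleaved with linear maps independent of $x$. Since the messages are classical and the initial state is a product,
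\[
\Pr[\tau,\text{ outputs }a,b\mid x]=|\Theta_\tau^{ab}(x)|^2,
\qquad
\Theta_\tau^{ab}=\alpha_{\tau,a}\otimes\beta_{\tau,b},
\]
where $\alpha_{\tau,a}$ and $\beta_{\tau,b}$ have degree at most $q$. Let $\Theta_\tau$ be the direct sum of the four functions $\Theta_\tau^{ab}$. It has degree at most $d$, and $\sum_\tau\|\Theta_\tau\|^2=1$.

\paragraph{The Attack.}
Let $\delta=c/(d^4\log^2d)$. Given $\tau$ and the answers $\rho$ obtained so far, query any free coordinate $i$ with
\[
\Inf_i(\Theta_{\tau,\rho})>\eta\delta\,\|\Theta_{\tau,\rho}\|^2 .
\]
When none remains, compute the posterior probabilities $p_{ab}=\|\Theta_{\tau,\rho}^{ab}\|^2/\|\Theta_{\tau,\rho}\|^2$. Output the bit $b$ with the larger $p_{bb}$.

\paragraph{Query Complexity.}
Let $\mu(\rho)$ be the uniform measure of the subcube of $\rho$. The attack reaches $(\tau,\rho)$ with probability $\mu(\rho)\|\Theta_{\tau,\rho}\|^2$. Grow its decision trees one node at a time, and consider the sum over the current leaves of
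\[
\mu(\rho)\sum_{i\text{ free}}\Inf_i(\Theta_{\tau,\rho}).
\]
This sum is nonnegative and starts at most $d$. A query removes the influence of the queried coordinate and preserves the others on average. It therefore decreases the sum by at least $\eta\delta$ times the probability of reaching that node. The expected number of queries is at most $d/(\eta\delta)$.

\paragraph{Success Probability.}
Fix a final node reached with positive probability. Omit $\tau,\rho$ from the notation, and scale so that $\|\Theta\|=1$. Put $u=\min\{p_{00},p_{11}\}$ and $v=p_{01}+p_{10}$. The conditional failure probability is $u+v$.

Suppose that $u\ge\eta$. After normalization, $\Theta^{00}$ and $\Theta^{11}$ have all influences at most $\delta$. The product form gives $|\Theta^{00}||\Theta^{11}|=|\Theta^{01}||\Theta^{10}|$ at every point. By Theorem~\ref{thm:robust}, Cauchy--Schwarz, and \eqref{eq:hyper},
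\[
u^2d^{-Cd}\le\E\,|\Theta^{00}|^2|\Theta^{11}|^2=\E\,|\Theta^{01}|^2|\Theta^{10}|^2
\le\|\Theta^{01}\|_4^2\|\Theta^{10}\|_4^2\le9^dp_{01}p_{10}\le9^dv^2 .
\]
In either case, $u\le\eta+3^dd^{Cd/2}v$. The mean of $v$ over final nodes is $\gamma$. Hence the attack fails with probability at most $\eta+(1+3^dd^{Cd/2})\gamma$.
\end{proof}

\small
\begin{thebibliography}{BBCMW01}

\bibitem[AA14]{AA14} S. Aaronson and A. Ambainis. The need for structure in quantum speedups. \emph{Theory of Computing}, 10:133--166, 2014.

\bibitem[ABK21]{ABK21} A. Anshu, S. Ben-David, and S. Kundu. On query-to-communication lifting for adversary bounds. In \emph{CCC}, 2021.

\bibitem[ACC+22]{ACC22} P. Austrin, H. Chung, K.-M. Chung, S. Fu, Y.-T. Lin, and M. Mahmoody. On the impossibility of key agreements from quantum random oracles. In \emph{CRYPTO}, 2022.

\bibitem[BBC+01]{BBCMW01} R. Beals, H. Buhrman, R. Cleve, M. Mosca, and R. de Wolf. Quantum lower bounds by polynomials. \emph{J. ACM}, 48(4):778--797, 2001.

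\bibitem[BGVV23]{BGVV23} S. Bouaziz-Ermann, A. B. Grilo, D. Vergnaud, and Q.-H. Vu. Towards the impossibility of quantum public key encryption with classical keys from one-way functions. Preprint, 2023.

\bibitem[BM09]{BM09} B. Barak and M. Mahmoody-Ghidary. Merkle puzzles are optimal. In \emph{CRYPTO}, 2009.

\bibitem[CE26]{CE26} \emph{Classical eavesdroppers break public-key encryption from quantum random oracles}. arXiv:2612.11454, 2026.

\bibitem[CKT26]{CKT26} A. Cakan, D. Khurana, and K. Tomer. Impossibility of PKE from quantum random oracles via a strong Aaronson--Ambainis simulation theorem. arXiv:2612.06198, 2026.

\bibitem[CLM23]{CLM23} K.-M. Chung, Y.-T. Lin, and M. Mahmoody. Black-box separations for non-interactive classical commitments in a quantum world. In \emph{EUROCRYPT}, 2023.

\bibitem[IR89]{IR89} R. Impagliazzo and S. Rudich. Limits on the provable consequences of one-way permutations. In \emph{STOC}, 1989.

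\bibitem[KKWY26]{KKWY26} R. Kothari, M. Kovacs-Deak, D. Wang, and R. Z. Yang. Rational degree is polynomially related to degree. Preprint, 2026.

\bibitem[KNVY26]{KNVY26} F. Kitagawa, R. Nishimaki, A. Villanyi, and T. Yamakawa. Towards the impossibility of imperfectly complete key agreement in the QROM. arXiv:2608.17610, 2026.

\bibitem[LLLL26]{LLLL26} L. Li, Q. Li, X. Li, and Q. Liu. Impossibility of perfectly complete many-round key agreement in the QROM. arXiv:2608.03824, 2026.

\bibitem[Mid04]{Mid04} G. Midrij\=anis. Exact quantum query complexity for total Boolean functions. arXiv:quant-ph/0403168, 2004.

\bibitem[MP12]{MP12} M. Mahmoody and R. Pass. The curious case of non-interactive commitments. In \emph{CRYPTO}, 2012.

\bibitem[NS94]{NS94} N. Nisan and M. Szegedy. On the degree of Boolean functions as real polynomials. \emph{Computational Complexity}, 4:301--313, 1994.

\bibitem[O'D14]{OD14} R. O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

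\bibitem[Oli26]{Oli26} I. C. Oliveira. Unconditional quantum PAC learning advantage in the large error regime. arXiv:2610.23268, 2026.

\bibitem[OSSS05]{OSSS05} R. O'Donnell, M. Saks, O. Schramm, and R. A. Servedio. Every decision tree has an influential variable. In \emph{FOCS}, 2005.

\bibitem[Rei11]{Rei11} B. W. Reichardt. Reflections for quantum query algorithms. In \emph{SODA}, 2011.

\bibitem[Tur26]{Tur26} D. Turturean. A proof of the Aaronson--Ambainis conjecture. arXiv:2611.09773, 2026.

\end{thebibliography}
\end{document}
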